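\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ve}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Hasse-Witt matrices and subadditivity]{Higher Hasse-Witt matrices and the subadditivity of higher multiplier ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The higher multiplier ideals of a complex hypersurface depend on a real exponent and on a Hodge level. We prove that they are subadditive in both parameters, for arbitrary singularities. This gives a multiplicative containment between consecutive Hodge ideals and a bound for every gap in the spectrum of an isolated singularity. The proof is $p$-adic and uses a local form of the generalized Hasse-Witt matrix of Adolphson and Sperber. We also show, as they predicted, that their matrix represents Katz's higher Hasse-Witt operation, provided $p$ exceeds the Ax exponent by at least two.
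\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a finite field of characteristic $p$ and let $W$ be its ring of Witt vectors, with Frobenius automorphism $\sigma$. Extend $\sigma$ to an endomorphism $\phi$ of $W[x_1,\dots,x_n]$ by $\phi(x_i)=x_i^p$. For a polynomial $f$ in this ring, set
\begin{equation}\label{Delta}
\Delta=\frac{f^p-\phi(f)}{p}.
\end{equation}

Suppose first that $f$ is homogeneous of degree $d$ and defines a hypersurface $X\subseteq{\mathbb P}^{n-1}_k$. Put $\mu=\lceil n/d\rceil-1$ and $m=(p-1)(\mu+1)$. Adolphson and Sperber \cite{AS} introduced the matrix
\begin{equation}\label{ASmatrix}
A_{uv}=(-1)^{\mu+1}\cdot\big(\text{coefficient of $x^{pu-v}$ in $f^m/m!$}\big),
\end{equation}
where $u$ and $v$ run through the vectors of positive integers with sum $(\mu+1)d$. They proved that its entries lie in $W$. When $d\nmid n-1$, they proved that it determines mod $p$ the nontrivial factor of the zeta function of $X$, normalized by Ax's theorem. They expected it to represent a higher Hasse-Witt operation in the sense of Katz \cite[Section 2.3.4]{K}. Our first result confirms this outside small characteristic.

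\begin{theorem}\label{HW}
Suppose that $X$ is smooth, $n,d\geq3$, $d\nmid n-1$, and $p\geq\mu+2$. Then $H^{n-2-\mu}(X,\Omega^\mu_X)$ is naturally isomorphic to $H^{n-1}({\mathbb P}^{n-1},\cO(-(\mu+1)d))$, and Katz's operation corresponds to
\[ h\longmapsto f^{p-1-\mu}(-\Delta)^\mu h^p. \]
This map sends $x^{-u}$ to $\sum_vA_{uv}x^{-v}$.
\end{theorem}

We have not settled the case $p\leq\mu+1$.

The products $f^r\Delta^l$ make sense for all $r$ and $l$, and $f$ need not be homogeneous or have a smooth zero set. We use them to prove a theorem in characteristic zero. Let $Y$ be a smooth complex variety and let $D$ be an effective divisor with local equation $f$. Let $\cB_f=\bigoplus_{i\geq0}\cO_Y\partial_t^i$ be the direct image of $\cO_Y$ under the graph embedding, with its Kashiwara-Malgrange filtration $V$. For an integer $i\geq0$ and a real number $\alpha\geq0$, define
\[ \cJ_i(D,\alpha)=\{g_i\mid g_0+g_1\partial_t+\cdots+g_i\partial_t^i\in V^{>\alpha}\cB_f\text{ for some }g_0,\dots,g_{i-1}\}. \]
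These are the higher multiplier ideals of Schnell and Yang \cite{SY}, which go back to Saito \cite{S}. By Budur and Saito \cite{BS}, $\cJ_0(D,\alpha)$ is the multiplier ideal of $\alpha D$. The main result of this paper is the following.

\begin{theorem}\label{main}
For all integers $i,j\geq0$ and all real $\alpha,\beta\geq0$,
\[ \cJ_{i+j}(D,\alpha+\beta)\subseteq\cJ_i(D,\alpha)\cdot\cJ_j(D,\beta). \]
\end{theorem}

For $i=j=0$ this is contained in the subadditivity theorem of Demailly, Ein, and Lazarsfeld \cite{DEL}. Musta\c{t}\u{a} and Popa \cite{MP2,MP3} proved subadditivity theorems of another kind for Hodge ideals. Their bound at level $l$ is a sum over all decompositions $l=i+j$, so ideals of level $l$ occur on both sides. Theorem~\ref{main} holds for each decomposition separately, and so bounds each level by lower ones. We have not found such a statement in the literature. For $f=y^d$ one has $\cJ_i(D,\alpha)=(y^{(d-1)i+\lfloor d\alpha\rfloor})$, so equality occurs at every level.

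We give two consequences. For reduced $D$, the Hodge ideal $I_{i+1}(D)$ is known to lie in both $I_i(D)$ and the adjoint ideal ${\rm adj}(D)$ \cite{MP1}. Modulo the equation of $D$, it lies in their product.

\begin{corollary}\label{Hodge}
If $D$ is reduced, then $I_{i+1}(D)\subseteq{\rm adj}(D)\cdot I_i(D)+\cO_Y(-D)$ for all $i\geq0$.
\end{corollary}

Ein, Lazarsfeld, Smith, and Varolin \cite{ELSV} bounded the gaps between jumping numbers of multiplier ideals. For an isolated singularity this concerns the part of the Steenbrink spectrum lying in $(0,1)$. Their argument now applies to the whole spectrum, which we normalize to lie in $(0,\dim Y)$.

\begin{corollary}\label{spectrum}
Let $\tilde\alpha$ be the least spectral number of an isolated hypersurface singularity, and let $\beta<\beta'$ be consecutive spectral numbers. Then $\beta'-\beta\leq2\tilde\alpha$. If no integer lies strictly between them, then $\beta'-\beta\leq\tilde\alpha$.
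\end{corollary}

Theorem~\ref{HW} is proved in Section 2, and Theorem~\ref{main} in Sections 3--7. We reduce to an isolated critical point and attach to it a differential module of finite rank. Dwork's method \cite{Dw} gives this module a Frobenius structure. The main point is that the Frobenius matrix is meromorphic, which forces it to respect $V$. The corollaries are proved in Section 8.

The idea of deducing subadditivity from Frobenius powers is due to Hara and Yoshida \cite{HY}. Modulo $p$, our operator is a form of the twisted Cartier isomorphism of Ogus and Vologodsky \cite{OV}. The element $\Delta$ also occurs in the Fedder-type criteria of \cite{KTY}. For other approaches to the Hodge theory of singularities through characteristic $p$, see Dodd \cite{Do} and Kawakami and Witaszek \cite{KW1,KW2}.

\section{Proof of Theorem \ref{HW}}

Put $w=n-2$ and ${\mathbb P}={\mathbb P}^{n-1}_k$. The hypotheses give $\mu d\leq n-2$, hence $2\mu<w$. Let ${\mathcal D}$ be the divided power envelope of $X$ in ${\mathbb P}$. The complex $K={\mathcal D}\otimes\Omega^\bullet_{\mathbb P}$ is filtered quasi-isomorphic to $\Omega^\bullet_X$ \cite[Theorem 7.2]{BO}. The term of ${\rm gr}^lK$ in degree $i$ is $\Omega^i_{\mathbb P}|_X(-(l-i)d)$, for $0\leq i\leq l$.

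If $1\leq i\leq l\leq\mu$, this sheaf has no cohomology in degrees $w-i$ and $w-i+1$, by Bott's formula. The only group that needs attention is $H^{n-1}({\mathbb P},\Omega^1(-ld))$, and it vanishes because $ld\leq n-2$. Thus for $l\leq\mu$,
\begin{equation}\label{grl}
H^{w-l}(X,\Omega_X^l)\cong H^w(X,\cO_X(-ld))\cong H^{n-1}({\mathbb P},\cO(-(l+1)d)).
\end{equation}
This space is zero for $l<\mu$. For $l=\mu$ it has the basis $\{x^{-u}\}$. The inverse Cartier operator therefore maps $H^{w-\mu}(X,\Omega^\mu_X)$ into $H^w_{\rm dR}(X)$, and $H^w_{\rm dR}(X)$ projects onto $H^{w-\mu}(X,\Omega_X^\mu)$. Katz's operation is the composite.

Since $\mu\leq p-2$, the first of these maps is induced by the divided Frobenius $\phi/p^\mu:{\rm gr}^\mu K\to K$ \cite[Part II]{FM}. The second can be read off from the projection
\[ K\to{\mathcal D}/{\rm Fil}^{\mu+1}=\cO_{\mathbb P}/(f^{\mu+1}). \]
In this quotient $\phi(f)/p=(p-1)!\,f^{[p]}-\Delta$ becomes $-\Delta$. So $gf^\mu\in{\rm gr}^\mu{\mathcal D}$ is sent to $g^p(-\Delta)^\mu$.

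Consider the exact sequences
\begin{gather*}
0\to\cO(-(\mu+1)d)\xrightarrow{f}\cO(-\mu d)\to\cO_X(-\mu d)\to0,\\
0\to\cO(-(\mu+1)d)\xrightarrow{f^{\mu+1}}\cO\to\cO/(f^{\mu+1})\to0.
\end{gather*}
The maps $g\mapsto gf^\mu$ and $g\mapsto g^p(-\Delta)^\mu$ of the middle terms extend to morphisms from the first sequence to the second. On the left-hand terms they induce, respectively, the identity and $h\mapsto f^{p-1-\mu}(-\Delta)^\mu h^p$. This proves the formula for Katz's operation.

It remains to compare with \eqref{ASmatrix}. Write $m=p\mu+r$ with $r=p-1-\mu$, so that $f^m=f^r(p\Delta+\phi(f))^\mu$. If a monomial $x^{pa}$ of $\phi(f)$ divided $x^{pu-v}$, we would have $a_i\leq u_i-1$ for all $i$. This would give $n\leq\mu d$, which is false. Hence $x^{pu-v}$ has the same coefficient in $f^m$ and in $p^\mu f^r\Delta^\mu$. By Wilson's theorem,
\[ m!/p^\mu\equiv(-1)^\mu\mu!\,r!\equiv-1\pmod p. \]
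So $A_{uv}$ is congruent to the coefficient of $x^{pu-v}$ in $f^r(-\Delta)^\mu$, as required.

\section{Reduction to an isolated critical point}

From now on $n=\dim Y$, and $f$ is a nonconstant regular function on $Y$. Put $z=\partial_t^{-1}$. On the microlocalization $\tilde\cB=\cO_Y[z,z^{-1}]$ of $\cB_f$, a vector field $\xi$ acts as $\xi-z^{-1}\xi(f)$, and $s=\partial_tt$ acts as
\[ s=z\partial_z+z^{-1}f. \]
We use the following properties of the microlocal filtration $V$ on $\tilde\cB$; see \cite[Sections 1.1 and 2.1]{MSS}.
\begin{enumerate}
\item It is decreasing and exhaustive, with jumps in $M^{-1}{\mathbb Z}$ for some integer $M$.
\item Each $V^\lambda$ is locally finitely generated over ${\mathcal D}_Y[z]$, and $zV^\lambda=V^{\lambda+1}$.
\item The operator $s$ preserves $V^\lambda$, and $s-\lambda$ is nilpotent on $V^\lambda/V^{>\lambda}$.
\item We have $\cO_Y\subseteq V^{>0}$, and $V^\lambda=\tilde\cB$ off the singular locus of $f=0$.
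\end{enumerate}
Let $\fv^\lambda=\fv^\lambda(f)$ be the ideal of constant terms of sections of $V^\lambda\cap\cO_Y[z]$, and define $\fv^{>\lambda}$ in the same way. Applying $zs$ and $z\xi$ shows that
\begin{equation}\label{Jv}
(f,J)\,\fv^{\lambda-1}\subseteq\fv^\lambda,
\end{equation}
where $J$ is the Jacobian ideal of $f$.

One has $\cJ_i(D,\alpha)=\fv^{>i+\alpha}$ for $0\leq\alpha<1$, and $\cJ_i(D,\alpha+1)=f\cJ_i(D,\alpha)$ for $\alpha\geq0$ \cite[Section 1]{SY}. These ideals do not change if $\alpha$ is slightly increased. So Theorem~\ref{main} is equivalent to the following statement, in which braces denote fractional parts.

\begin{proposition}\label{micro}
Let $\lambda,\lambda'>0$, with $\lambda$, $\lambda'$, and $\lambda+\lambda'$ irrational. Put $\kappa=\lfloor\{\lambda\}+\{\lambda'\}\rfloor$. Then
\[ f^\kappa\,\fv^{\lambda+\lambda'-\kappa}\subseteq\fv^\lambda\,\fv^{\lambda'}. \]
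\end{proposition}

It suffices to check this in the local ring $(\cO,\fm)$ of a singular point of $f=0$.

\begin{lemma}\label{approx}
Let $0<\epsilon<1$ and $h\in\fm^\nu$, with $f+h\neq0$ and $\nu\epsilon\geq a+n$. Then $\fv^\lambda(f+h)\subseteq\fv^{\lambda-\epsilon}(f)+\fm^a$.
\end{lemma}

\begin{proof}
We may assume $h\neq0$. By the Thom-Sebastiani theorem \cite[(2.2.3)]{MSS}, the ideal $\fv^\lambda$ of the function $f(y)+h(y')$ on $Y\times Y$ is locally
\[ \sum_\beta\fv^{\lambda-\beta}(f)\boxtimes\fv^\beta(h). \]
The restriction theorem \cite[Theorem 1.2]{SY} says that $\fv^\lambda$ of a nonzero restriction to a smooth hypersurface is contained in the restriction of $\fv^\lambda$. Cutting down to the diagonal gives
\[ \fv^\lambda(f+h)\subseteq\sum_\beta\fv^{\lambda-\beta}(f)\,\fv^\beta(h). \]
The terms with $\beta\leq\epsilon$ lie in $\fv^{\lambda-\epsilon}(f)$. For $\beta>\epsilon$, the ideal $\fv^\beta(h)$ lies in the multiplier ideal of $h^\epsilon$. That ideal lies in $\fm^{\lfloor\nu\epsilon\rfloor-n+1}$, as one sees by blowing up the point.
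\end{proof}

If $\lambda$ is irrational, then $\fv^\bullet(f)$ is constant on $[\lambda-\epsilon,\lambda+\epsilon]$ for small $\epsilon$. Apply the lemma twice, exchanging $f$ and $f+h$. We get
\[ \fv^\lambda(f+h)+\fm^a=\fv^\lambda(f)+\fm^a \]
for all $h\in\fm^\nu$, once $\nu$ is large.

Choose \'etale coordinates $y_1,\dots,y_n$. Take for $f+h$ the Taylor polynomial of $f$ of degree $\nu-1$ plus a general linear combination of the $y_i^\nu$. By Bertini's theorem, this polynomial has an isolated critical point at the origin. If Proposition~\ref{micro} holds for such polynomials, it holds for $f$ modulo every $\fm^a$, and hence for $f$ by Krull's theorem.

In Sections 4--7 we therefore assume that $f\in(y)^2\subseteq{\mathbb C}[y_1,\dots,y_n]$ has an isolated critical point at the origin, and we work in the local ring there.

\section{A differential module of finite rank}

Let $L$ be a field of characteristic zero. We say that $S\in M_N(L((z)))$ \emph{has weights} $\alpha_1,\dots,\alpha_N\in{\mathbb Q}$ if $\ord_zS_{ij}\geq\alpha_j-\alpha_i$ for all $i,j$ and the matrix
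\[ S^\circ_{ij}=\big(\text{coefficient of $z^{\alpha_j-\alpha_i}$ in $S_{ij}$}\big)-\alpha_i\delta_{ij} \]
is nilpotent. The coefficient of a nonintegral power of $z$ is understood to be zero.

\begin{lemma}\label{horizontal}
Suppose that $S_1$ has weights $\alpha_j$, that $S_2$ has weights $\beta_i$, and that $C\in M_N(L((z)))$ satisfies $zC'+S_2C=CS_1$. Then $\ord_zC_{ij}\geq\alpha_j-\beta_i$.
\end{lemma}

\begin{proof}
Assume $C\neq0$. Let $\gamma$ be the least value of $\ord_zC_{ij}+\beta_i-\alpha_j$, and let $C^\circ_{ij}$ be the coefficient of $z^{\gamma+\alpha_j-\beta_i}$ in $C_{ij}$. The equation gives $\gamma C^\circ=C^\circ S_1^\circ-S_2^\circ C^\circ$. The right-hand side is a nilpotent operator applied to $C^\circ\neq0$, so $\gamma=0$.
\end{proof}

Put $x_i=1+y_i$, $\vartheta_i=x_i\,\partial/\partial x_i$, and $f_i=\vartheta_if$, so that $J=(f_1,\dots,f_n)$. Define
\[ \nabla_i=\vartheta_i-z^{-1}f_i,\qquad D_i=z\nabla_i. \]
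The $\nabla_i$ commute with each other and with $s$.

Choose monomials $g_j$ forming a basis of ${\mathbb C}[[y]]/J$. Since the $f_i$ form a regular sequence, every element of ${\mathbb C}[[y]]$ is uniquely a series in the products $f^Ig_j$, where $f^I=\prod f_i^{I_i}$. Choose a finitely generated subring $B_0\subseteq{\mathbb C}$ containing $1/M$ and the coefficients of $f$. Take it large enough that $(y)^b\subseteq JB_0[[y]]$ for some $b$ and that the $g_j$ span $B_0[[y]]/J$. The expansion then exists and is unique over $B_0$. Hence $B[[y]]/J^l$ is free on $\{f^Ig_j\}_{|I|<l}$ for every $B_0$-algebra $B$ and every $l$.

We have $D^Ig_j\equiv\pm f^Ig_j\pmod z$, and $D^Ig_j$ tends to zero $(y,z)$-adically. So the $D^Ig_j$ form a topological basis of $B[[y,z]]$ over $B[[z]]$. It follows that for each integer $e\geq1$, the module
\[ H_B=B[[y,z]]\Big/\sum_{|I|=e}D^IB[[y,z]] \]
is free over $B[[z]]$ on $\{D^Ig_j\}_{|I|<e}$, and that $H_B/zH_B=B[[y]]/J^e$. Let $N$ be its rank. The operator $zs=z^2\partial_z+f$ acts on $H_B$. For $e=1$, $H_{\mathbb C}$ is the formal Brieskorn lattice.

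\begin{proposition}\label{basis}
Fix $\Lambda>0$. For all large $e$, the module $H_{\mathbb C}$ has a basis $\ve_1,\dots,\ve_N$, represented by polynomials, with the following properties.

{\rm(a)} The matrix $S$ defined by $s\ve_j=\sum_iS_{ij}\ve_i$ has positive weights $\alpha_1,\dots,\alpha_N$ in $M^{-1}{\mathbb Z}$.

{\rm(b)} For $\lambda\leq\Lambda$, we have $J^e\subseteq\fv^\lambda$, and $\fv^\lambda/J^e$ is spanned by the reductions mod $z$ of the $\ve_i$ with $\alpha_i\geq\lambda$.
\end{proposition}

\begin{proof}
Write $H=H_{\mathbb C}$ and $G=H[1/z]$. Let $V^\lambda G$ be the ${\mathbb C}[[z]]$-span of the image of $V^\lambda\tilde\cB$ in $G$. By property (2), and because the image of $\nabla^I\tilde\cB$ is zero for $|I|\geq e$, it lies in $z^{-c}H$ for some $c$. By (4), $H\subseteq V^{>0}G$. Thus the $V^\lambda G$ are lattices, $zV^\lambda G=V^{\lambda+1}G$, and property (3) holds for them.

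Let $U^\lambda$ be the image of $H\cap V^\lambda G$ in $\cO/J^e$. Choose a basis of $\cO/J^e$ adapted to $U^\bullet$, with jumps $\alpha_i$, and lift it to elements $\ve_i\in H\cap V^{\alpha_i}G$. These may be changed by multiples of a high power of $z$, so we may take them to be polynomials. Successively removing lowest terms shows that
\[ V^\lambda G=\bigoplus_iz^{\lceil\lambda-\alpha_i\rceil}{\mathbb C}[[z]]\,\ve_i. \]
Property (3) now gives (a).

For (b) we must show that $\fv^\lambda$ is the inverse image of $U^\lambda$ in $\cO$. It is clearly contained in that inverse image. Only finitely many $\lambda$ need be considered, so fix one and put $Q=\tilde\cB/V^\lambda$. This ${\mathcal D}$-module is supported at the origin. Kashiwara's lemma, in the formal coordinates $\log x_i$, shows that it is free over ${\mathbb C}[\nabla_1,\dots,\nabla_n]$. The image $E$ of $\cO[z]$ in $Q$ has finite dimension, since $z^j\cO\subseteq V^j$. Hence $E\cap(\nabla)^eQ=0$ for large $e$.

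The projection to $Q$ extends by continuity to ${\mathbb C}[[y,z]][1/z]$. It induces a map $G\to Q/(\nabla)^eQ$ that kills $V^\lambda G$. Suppose that $g\in\cO$ has its class in $U^\lambda$. Then some $\hat g\in g+z{\mathbb C}[[y,z]]$ represents an element of $V^\lambda G$. The image of $\hat g$ in $Q$ lies in $E\cap(\nabla)^eQ=0$. A close enough approximation to $\hat g$ in $g+z\cO[z]$ has the same image, so it lies in $V^\lambda$. Thus $g\in\fv^\lambda$.
\end{proof}

Fix such an $e$, large enough that also $J^e\subseteq(\fv^\Lambda)^2$. Enlarge $B_0$ so that the $\ve_i$ form a basis of $H_{B_0}$ and $B_0$ is smooth over ${\mathbb Z}$. Then $zS$ has entries in $B_0[[z]]$.

For $\lambda\leq\Lambda$, let $\fv^\lambda_B\subseteq B[[y]]$ be the inverse image of the $B$-span of $\{\ve_i\mid\alpha_i\geq\lambda\}$ in $B[[y]]/J^e$. By (b), $\fv^\lambda_{B_0}=B_0[[y]]\cap\fv^\lambda_{\mathbb C}$. So the $\fv^\lambda_B$ are ideals and satisfy \eqref{Jv}, first for $B_0$ and then for every $B$.

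\section{The Frobenius operator}

Choose a homomorphism from $B_0$ to a finite field $k$, and lift it to $W$ by smoothness. We assume throughout that $p$ is large in terms of the data already chosen. Put $R=W[[y]]$, with maximal ideal ${\mathfrak M}=(p,y)$. Define $\phi$ and $\Delta$ as in the Introduction, using $x_i=1+y_i$.

Every $g\in R$ is uniquely $\sum x^a\phi(g_a)$ with $0\leq a_i<p$. Put $\psi(g)=g_0$. Then
\[ \psi(\phi(h)g)=h\psi(g),\qquad\psi\vartheta_i=p\vartheta_i\psi,\qquad\vartheta_i\phi=p\phi\vartheta_i. \]
Define
\[ \theta=\exp\Big(-\frac fz-\frac{\phi(f)}{pz^p}\Big)=\sum_{m\geq0}\theta_mz^{-m}. \]
Since $p$ is odd, $\theta=E(-f/z)\exp(\Delta/z^p)$, where $E(T)=\exp(T+T^p/p)$. The series $E(T)$ is the Artin-Hasse series times $\prod_{i\geq2}\exp(-T^{p^i}/p^i)$. Therefore
\begin{equation}\label{theta}
\theta_m=\sum_{r+pl=m}c_{rl}f^r\Delta^l,\qquad\ord_pc_{rl}\geq-3m/p^2.
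\end{equation}
The $c_{rl}$ are integral when $m<p^2$, and $c_{rl}=\pm1/(r!\,l!)$ when $r,l<p$.

Because $f\in(y)^2$, both $f^p$ and $\phi(f)$ lie in $(y)^p+(p^2)$. Thus $\Delta\in(y)^p+(p)$. As $\phi({\mathfrak M})R=(p,y_1^p,\dots,y_n^p)$, we get
\begin{equation}\label{psiest}
\psi(f^r\Delta^lR)\subseteq{\mathfrak M}^{\lceil m/p\rceil-n}\qquad(r+pl=m),
\end{equation}
where nonpositive powers denote the unit ideal.

Let $\cE_0$ be the $p$-adic completion of $W((z))$. Let $H^*$ be the base change of $H_W$ along the map $W[[z]]\to\cE_0$ given by $z\mapsto-pz^p$. We give it the basis $\ve_i\otimes1$ and the operator
\[ s^*=z\partial_z+S^*,\qquad S^*=pS(-pz^p). \]
For $h\in R$, write $[h]$ for the class of $h\otimes1$ in $H^*$, and extend this notation linearly over $\cE_0$. From the definitions,
\begin{equation}\label{target}
s^*[h]=-z^{-p}[fh],\qquad[(D^*)^Ih]=0\ \text{ for }|I|=e,
\end{equation}
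where $D_i^*=-pz^p\vartheta_i-f_i$.

Put $c=(b+1)e$. An element of $(y)^\nu$ with $\nu\geq c$ can be written $\sum_{|I|=e}f^Ih_I$ with $h_I\in(y)^{\nu-be}$. So in $H_W$ it equals an element of $z(y)^{\nu-c}R[z]$. By iteration, $(y)^{cj}$ maps into $z^jH_W$. Hence the coordinates of $[{\mathfrak M}^\nu]$ lie in $p^{\lfloor\nu/c\rfloor}W[[z]]$.

For $g\in R$, define
\[ \cC(g)=\sum_{m\geq0}z^{-m}[\psi(\theta_mg)]. \]
By \eqref{theta} and \eqref{psiest}, the $m$-th term has valuation at least
\[ \frac{m/p-n}{c}-1-\frac{3m}{p^2}. \]
This tends to infinity with $m$, and it is at least $1$ for $m\geq p^2$. Both statements remain true if we apply up to $e$ of the derivations $\vartheta_i$ to $\psi(\theta_mg)$. So $\cC(g)\in H^*$, and the termwise computations below are justified.

Modulo any power of $p$, the elements of $\cC(R)$ have poles of bounded order. We may therefore extend $\cC$ to $R((z))$ by $\cC(\sum z^jg_j)=\sum z^j\cC(g_j)$. It is $\sigma^{-1}$-semilinear.

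\begin{proposition}\label{frob}
The map $\cC$ factors through $H_W[1/z]$. Its matrix $C$ lies in ${\rm GL}_N(\cE_0)$ and satisfies
\[ zC'+S^*C=C\,S^{\sigma^{-1}}. \]
\end{proposition}

\begin{proof}
We have $\vartheta_i\theta=-(z^{-1}f_i+z^{-p}\phi(f_i))\theta$. Therefore
\begin{equation}\label{intertwine}
\psi(\theta\nabla_ig)=(p\vartheta_i+z^{-p}f_i)\psi(\theta g)=-z^{-p}D_i^*\psi(\theta g).
\end{equation}
With \eqref{target}, this gives the factorization. Similarly, $z\partial_z\theta=(z^{-1}f+z^{-p}\phi(f))\theta$ gives $\cC s=s^*\cC$, which is the differential equation.

Put $\bar R=k[[y]]$. Then $H^*/pH^*=(\bar R/J^e)((z))$, and the reduction of $\cC$ is
\begin{equation}\label{Cbar}
\bar\cC(g)=\psi(\bar\theta g),\qquad\bar\theta=\sum_{m<p^2}\theta_mz^{-m}\bmod p.
\end{equation}
For an ideal ${\mathfrak b}\subseteq\bar R$, let ${\mathfrak b}^{[p]}$ be the ideal generated by the $p$-th powers of its elements. The element $\bar\theta-1$ is nilpotent in $(\bar R/(J^e)^{[p]})[z^{-1}]$, so $\bar\theta$ is a unit there. Since $\psi$ is surjective,
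\begin{equation}\label{onto}
\bar\cC(\bar R[z,z^{-1}])=(\bar R/J^e)[z,z^{-1}].
\end{equation}
So $C$ is invertible mod $p$, and hence invertible.
\end{proof}

\section{The order of the Frobenius matrix}

The entries of $C$ could a priori contain infinitely many negative powers of $z$. We rule this out by a variant of Christol's transfer theorem \cite{Ch}. Put $L=W[1/p]$, $\cE=\cE_0[1/p]$, and $\cE^+=W[[z]][1/p]$. Let $\cE^-\subseteq\cE$ be the ring of series that contain no positive power of $z$.

\begin{lemma}\label{transfer}
Suppose that $P\in M_N(\cE^+)$, $P_0\in M_N(L)$, and $Z\in{\rm GL}_N(\cE)$ satisfy $zZ'+P_0Z=ZP$. Then $Z\in{\rm GL}_N(\cE^+[1/z])$.
\end{lemma}

\begin{proof}
The ring $\cE^+[1/z]$ is $p$-adically dense in $\cE$. So there is a matrix $F$ over it with $ZF\in1+pM_N(\cE_0)$. We can remove the positive powers of $z$ from $ZF$, one power of $p$ at a time, by multiplying $F$ on the right by elements of $1+pM_N(W[[z]])$. Thus we may assume that $Z_-=ZF$ lies in ${\rm GL}_N(\cE^-)$.

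Choose $a$ so that $z^aF$ has entries in $\cE^+$, and put
\[ {\mathcal P}=\{v\in z^{-a}(\cE^+)^N\mid Zv\in(\cE^-)^N\}. \]
This space contains the columns of $F$. By Weierstrass preparation, there is a nonzero polynomial $q$ such that $qz^{-a}F^{-1}$ has entries in $\cE^+$. For $v\in{\mathcal P}$, the vector $qF^{-1}v=qZ_-^{-1}Zv$ has entries in $\cE^+\cap z^{\deg q}\cE^-$. These are polynomials of bounded degree, so ${\mathcal P}$ has finite dimension over $L$.

Since $Z(z\partial_z+P)=(z\partial_z+P_0)Z$, the space $Z{\mathcal P}$ is stable under $z\partial_z+P_0$. It is therefore killed by $\chi(z\partial_z+P_0)$ for some nonzero polynomial $\chi$. The matrix $\chi(j+P_0)$ is invertible for all but finitely many $j\in{\mathbb Z}$, so $Z{\mathcal P}$ consists of Laurent polynomials. Hence $Z=Z_-F^{-1}$ and $Z^{-1}$ have entries in the fraction field of $\cE^+$.

The ring $\cE^+$ is a principal ideal domain whose nonzero primes are generated by separable polynomials. If $Z$ had a pole of order $j\geq1$ at a prime other than $(z)$, then $zZ'$ would have a pole of order $j+1$. This contradicts the differential equation. The same argument applies to $Z^{-1}$.
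\end{proof}

\begin{proposition}\label{order}
We have $C\in{\rm GL}_N(W((z)))$, and
\[ \ord_zC_{ij}\geq\alpha_j-p\alpha_i,\qquad\ord_z(C^{-1})_{ji}\geq p\alpha_i-\alpha_j. \]
\end{proposition}

\begin{proof}
Put $T={\rm diag}(z^{-\lfloor\alpha_i\rfloor})$ and $P=T^{-1}ST+T^{-1}zT'$. By Proposition~\ref{basis}(a), $P$ has entries in $W[[z]]$, and the eigenvalues of $P(0)$ are the $\{\alpha_i\}$. So there is a unique formal series $U=1+\sum_{j\geq1}U_jz^j$ with $zU'+PU=UP(0)$.

At the $j$-th step of the recursion for $U$ one inverts $j+{\rm ad}\,P(0)$, whose determinant is $\prod_{a,a'}(j+\{\alpha_a\}-\{\alpha_{a'}\})$. It follows that
\[ \ord_pU_j\geq-N^2\ord_p\big((M(j+1))!\big)\geq-\frac{2N^2Mj}{p-1}. \]
For large $p$, then, $U(-pz^p)\in{\rm GL}_N(W[[z]])$.

The matrix $Z=(TU)(-pz^p)^{-1}\,C\,T$ satisfies $zZ'+pP(0)Z=ZP^{\sigma^{-1}}$. By Lemma~\ref{transfer}, $C$ and $C^{-1}$ have entries in $\cE^+[1/z]\cap\cE_0=W((z))$.

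The matrix $S^{\sigma^{-1}}$ has weights $\alpha_j$. The matrix $S^*$ has weights $p\alpha_i$, because $(S^*)^\circ$ is conjugate to $pS^\circ$ by a diagonal matrix. Now apply Lemma~\ref{horizontal} to $C$ and to $C^{-1}$.
\end{proof}

Since $C$ and $C^{-1}$ are both integral, both estimates survive reduction mod $p$.

\section{Proof of Theorem \ref{main}}

We now work in $\bar R=k[[y]]$. If ${\mathfrak a}$ is an ideal, then $\psi({\mathfrak a})$ is the smallest ideal ${\mathfrak b}$ with ${\mathfrak a}\subseteq{\mathfrak b}^{[p]}$. Indeed, the components of $g$ are $g_a=\psi(x^{-a}g)$. For $m=pl+r$ with $0\leq r,l<p$, put
\[ \fd_m=f^r(\Delta,f^p,f_1^p,\dots,f_n^p)^l,\qquad T_m=\psi(\fd_m)+J^e,\qquad I_m=\psi(\theta_m\bar R)+J^e. \]
Set $\fd_m=T_m=0$ for $m<0$. By \eqref{theta}, $\fd_m=(\theta_m)+(f,J)^{[p]}\fd_{m-p}$. Thus
\begin{equation}\label{recursion}
T_m=I_m+(f,J)T_{m-p}.
\end{equation}

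\begin{lemma}\label{ideals}
Let $\lambda\in(0,\Lambda)$ be irrational. If $p$ is large and $|m-p\lambda|\leq2$, then $T_m=\fv^\lambda_k$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{sandwich}
I_m\subseteq\fv_k^\lambda\subseteq I_m+J\fv_k^{\lambda-1}.
\end{equation}
Let $g\in\bar R$. By Proposition~\ref{order}, the $i$-th coordinate of $\bar\cC(g)$ has order greater than $-p\alpha_i$. So the coefficient of $z^{-j}$ in $\bar\cC(g)$ involves only those $\ve_i$ with $\alpha_i>j/p$. Since $\lambda$ is irrational and $p$ is large, this coefficient lies in $\fv_k^\lambda$ for $j\geq m$, and in $\fv_k^{\lambda-1}$ for $j\geq m-p$. By \eqref{Cbar}, the first inclusion follows.

For the second inclusion, fix $i$ with $\alpha_i>\lambda$. For large $p$ we have $p\alpha_i-m\geq\max_j\alpha_j$. The estimate for $C^{-1}$ then gives $z^{-m}\ve_i=\bar\cC(g)$ for some $g\in\bar R[[z]]$. By \eqref{onto}, $\bar\cC(\bar R[z])$ contains every Laurent polynomial of sufficiently high order. Truncating $g$ and correcting the error, we may assume $g\in\bar R[z]$.

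Let ${\mathcal Z}$ be the group of Laurent polynomials over $\bar R/J^e$ whose coefficients all lie in $J$ and whose coefficient of $z^{-m}$ lies in $J\fv_k^{\lambda-1}$. We lower the degree of $g$ while preserving the congruence
\begin{equation}\label{congr}
\bar\cC(g)\equiv z^{-m}\ve_i\pmod{\mathcal Z}.
\end{equation}
Let $z^\nu g_\nu$ be the leading term of $g$, with $\nu\geq1$. The coefficient of $z^\nu$ in $\bar\cC(g)$ is $h_0=\psi(g_\nu)$, so $h_0\in J$. The kernel of $\psi$ on $\bar R$ is $\sum_a\vartheta_a\bar R$, so we can write $g_\nu=h_0^p+\sum_{a=1}^n\vartheta_ah_a$. Then
\[ z^\nu g_\nu=z^{\nu-1}\sum_af_ah_a+z^\nu\Big(h_0^p+\sum_a\nabla_ah_a\Big). \]
By \eqref{intertwine}, $\bar\cC$ sends the last term to
\[ z^\nu h_0\,\bar\cC(1)+z^{\nu-p}\sum_af_a\,\bar\cC(h_a). \]
This lies in ${\mathcal Z}$ by the first paragraph of the proof. So that term may be discarded, which lowers the degree. When $g$ has degree zero, the coefficient of $z^{-m}$ in \eqref{congr} gives $\ve_i\in I_m+J\fv_k^{\lambda-1}$. This proves \eqref{sandwich}.

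Suppose that $\lambda<1$. Then $T_m=I_m\supseteq\psi(f^{p-1}\bar R)$. The ideal $I_m^{[p]}$ is stable under each $\partial=\partial/\partial y_a$, and Cartier's identity gives $\partial^{p-1}(f^{p-1}\partial f)=-(\partial f)^p$. Hence $J\subseteq I_m$, and \eqref{sandwich} proves the lemma in this case.

For $\lambda>1$, induction on $\lfloor\lambda\rfloor$ gives $T_{m-p}=\fv_k^{\lambda-1}$. The lemma then follows from \eqref{Jv}, \eqref{recursion}, and \eqref{sandwich}.
\end{proof}

We can now prove Proposition~\ref{micro}. Take $\Lambda>\lambda+\lambda'$, and put $m=\lceil p\lambda\rceil$ and $m'=\lceil p\lambda'\rceil$. For large $p$, the carry in adding the last base-$p$ digits of $m$ and $m'$ is $\kappa$. Directly from the definition of $\fd_m$,
\[ f^{p\kappa}\,\fd_{m+m'-p\kappa}=\fd_m\fd_{m'}\subseteq T_m^{[p]}\,T_{m'}^{[p]}=(T_mT_{m'})^{[p]}. \]
Apply $\psi$ and use Lemma~\ref{ideals}. We obtain
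\begin{equation}\label{modp}
f^\kappa\,\fv_k^{\lambda+\lambda'-\kappa}\subseteq\fv_k^\lambda\,\fv_k^{\lambda'}+J^e.
\end{equation}

This inclusion says that certain vectors $f^\kappa\ve_l$ lie in the span of certain vectors $\ve_i\ve_j$. All these vectors come from the free module $B_0[[y]]/J^e$. If the inclusion failed over ${\mathbb C}$, the failure would be witnessed by a nonzero minor in $B_0$. It would then persist for every $B_0\to k$ not killing that minor, and such homomorphisms exist in arbitrarily large characteristic. So \eqref{modp} holds over ${\mathbb C}$. Since $J^e\subseteq(\fv^\Lambda)^2$, this proves Proposition~\ref{micro}, and with it Theorem~\ref{main}.

\section{Hodge ideals and the spectrum}

\begin{proof}[Proof of Corollary \ref{Hodge}]
By Saito \cite[Theorem 1]{S}, $I_i(D)$ agrees modulo $f$ with $\fv^{i+1}=\cJ_i(D,1-\epsilon)$, where $\epsilon>0$ is small. By \cite[(2.1.11)]{MSS}, we have ${\rm adj}(D)=\fv^{>1}=\cJ_1(D,0)$. Theorem~\ref{main} gives
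\[ \cJ_{i+1}(D,1-\epsilon)\subseteq\cJ_1(D,0)\,\cJ_i(D,1-\epsilon), \]
and the assertion follows on reducing modulo $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spectrum}]
The spectral numbers are the jumps of the filtration $\bar\fv^\bullet$ induced by $\fv^\bullet$ on $\cO/J$ \cite[Section 1]{JKSY}. In particular $\fv^{>\tilde\alpha}\subseteq\fm$.

Suppose that $\beta\leq\lambda<\beta'$ and $\{\lambda\}+\{\tilde\alpha\}<1$. Theorem~\ref{main} gives $\bar\fv^{>\lambda+\tilde\alpha}\subseteq\fm\,\bar\fv^{>\lambda}$. Since $\bar\fv^{>\lambda}\neq0$, Nakayama's lemma shows that there is a jump in $(\lambda,\lambda+\tilde\alpha]$. Thus
\begin{equation}\label{gap}
\beta'\leq\lambda+\tilde\alpha.
\end{equation}

Now suppose that $\beta'-\beta>\tilde\alpha$. Then \eqref{gap} fails for $\lambda=\beta$, so $\{\beta\}+\{\tilde\alpha\}\geq1$. The integer $j=\lceil\beta\rceil$ therefore satisfies $\beta<j\leq\beta+\{\tilde\alpha\}<\beta'$. This proves the second assertion. Taking $\lambda=j$ in \eqref{gap} gives $\beta'-\beta\leq\{\tilde\alpha\}+\tilde\alpha$, which proves the first.
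\end{proof}

\end{document}
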